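\documentclass[12pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*)}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\DZ}{\Delta_{\Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hy}{\mathsf{H}}
\newcommand{\Co}{\mathsf{C}}
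\newcommand{\uo}{\overline{u}}
\newcommand{\uu}{\underline{u}}

\begin{document}

\title{\Large Hydrodynamic limit of the dynamical wetting model\\ with $\delta$-pinning in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the macroscopic motion of a drop in the Gaussian dynamical wetting model with $\delta$-pinning, i.e., for sticky reflected distorted Brownian motion indexed by a large box in $\Z^d$. In the localized phase the height follows the heat equation on the wet region, and the contact line moves in such a way that the slope there equals $\sqrt{2F}$, where $F$ is the pinning free energy. More precisely, the rescaled height is asymptotically confined between the smallest and the largest viscosity solution of this free boundary problem. These coincide for generic initial profiles, for concave ones, and as long as a smooth solution exists. If $F=0$, the limit is the heat equation. The results hold in every dimension, for every pinning strength and for all times.
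\end{abstract}

\section{Introduction}

The dynamical wetting model with $\delta$-pinning and quadratic interaction on a finite set $\Lambda\subset\Z^d$ is the system of stochastic differential equations
\begin{equation}\label{sde}
d\phi_t(x)=\one_{(0,\infty)}\big(\phi_t(x)\big)\Big(\DZ\phi_t(x)\,dt+\sqrt2\,dB_t(x)\Big)+\frac1\beta\,\one_{\{0\}}\big(\phi_t(x)\big)\,dt,\qquad x\in\Lambda .
\end{equation}
Here $\phi_t(x)\ge0$, $\DZ\phi(x)=\sum_{|y-x|=1}(\phi(y)-\phi(x))$, the $B(x)$ are independent Brownian motions and $\beta>0$ is the pinning strength. For $d=2$ one may think of $\phi$ as the thickness of a liquid layer on an attractive wall. The model goes back to J.-D.~Deuschel and T.~Funaki \cite[Sect.~15.2]{Fu05}. It was constructed by means of Dirichlet forms in \cite{FGV16}. M.~Grothaus and R.~Vo{\ss}hall \cite{GV14} constructed it for every starting point and proved the strong Feller property, with a view to scaling limits.

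In the present paper we ask how a macroscopic drop moves under \eqref{sde}. We show that $N^{-1}\phi_{N^2t}(Nx)$ is governed, as $N\to\infty$, by the parabolic Bernoulli problem
\begin{equation}\label{fbp}
\partial_tu=\Delta u\quad\text{in }\{u>0\},\qquad\quad |\nabla u|=\sqrt{2F(\beta)}\quad\text{on }\partial\{u>0\},
\end{equation}
where $F(\beta)$ is the free energy of the equilibrium model. The second equation is Young's law. Thus the moving contact line keeps the equilibrium contact angle, whether it advances or recedes and however it is oriented relative to the lattice. Problem \eqref{fbp} is known from combustion theory \cite{CV95}. Viscosity solutions were studied by I.~Kim \cite{Ki03}, and uniqueness criteria are given in \cite{LVW01,Pe02}. In general the solution is not unique \cite{PY08}, and the wet region may change its topology.

For $\nabla\phi$ models without pinning the hydrodynamic limit is due to T.~Funaki and H.~Spohn \cite{FSp97}, and a reflecting wall was included in \cite{Fu03}. With pinning, the variational problem behind \eqref{fbp} appears in the equilibrium results of \cite{FSa04,BCF15}; see \cite{Fu05} for a survey. The closest dynamical result that we know is due to H.~Lacoin \cite{La14} and concerns the corner flip dynamics of a polymer, so that $d=1$. He obtains the heat equation in the delocalized phase. For an infinitely strong wall, which never releases a contact, he obtains a problem of the type \eqref{fbp}. For finite pinning strength he conjectures such a limit with the equilibrium slope, and at criticality he conjectures the heat equation. We prove the analogues of both conjectures for \eqref{sde}. The main point is that we do so in dimensions $d\ge2$, where the contact line is an extended object and where we are not aware of any earlier result of this kind. Equilibrium fluctuations in $d=1$, as in \cite{DEO19}, concern a different scaling.

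There are two obstacles. First, the contact line occupies a fraction $1/N$ of the sites, so that local equilibrium at most sites says nothing about it. Second, the rescaled height does not distinguish a dry wall from a wall covered by a thin film, although the two behave differently. We deal with both by using two intermediate scales $L\ll R\ll N$, which are powers of $\log N$. Monotonicity reduces the dynamics to auxiliary processes in domains of size $R$. These have so little entropy that, at a typical time, they are in equilibrium in \emph{all} boxes of size $L$ simultaneously. A deterministic barrier lemma carries the contact angle from scale $L$ to scale $R$. Reversibility then makes this information persist with a superpolynomially small error, and a second application of the same lemma carries it to scale $N$. The entropy estimate is in the spirit of \cite{GPV88}, and the use of monotonicity and relaxed limits in that of \cite{BS91}. No mixing property of the pinned phase is needed.

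The results are stated in Section \ref{secmain}. Section \ref{sectools} contains the required properties of the sticky dynamics and of its equilibrium measures. The limit is constructed in Section \ref{seclimit}. In Section \ref{secappl} we apply the result to classes of initial profiles for which the solution is unique.

\section{Main results}\label{secmain}

For a finite set $\Lambda\subset\Z^d$ let $\partial\Lambda$ be its outer vertex boundary. Configurations on $\Lambda$ are extended to $\partial\Lambda$ by a boundary condition $b\ge0$. Put $\Ham(\phi)=\frac12\langle\nabla\phi,\nabla\phi\rangle$, where the scalar product is the sum over all edges meeting $\Lambda$, and
\[
\mu^b_\Lambda(d\phi)=\frac1{Z^b_{\Lambda,\beta}}\,e^{-\Ham(\phi)}\prod_{x\in\Lambda}\big(d\phi(x)+\beta\,\delta_0(d\phi(x))\big)\qquad\text{on }[0,\infty)^\Lambda .
\]
We write $B_r(z)$ for an open Euclidean ball, or for the set of its lattice points, and $B_r=B_r(0)$. For $D\subset\R^d$ let $D_n=nD\cap\Z^d$. Our starting point is the following result, which apart from uniqueness is \cite[Theorems 2.3, 2.4 and Section 5.1]{GV14}.

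\begin{proposition}\label{propGV}
For every boundary condition and every starting point, \eqref{sde} has a weak solution, which is unique in law. It is a conservative $\mu^b_\Lambda$-symmetric diffusion with absolutely continuous transition probabilities. Its Dirichlet form is the closure of
\[
\E(f_1,f_2)=\int\sum_{x\in\Lambda}\one_{\{\phi(x)>0\}}\,\partial_xf_1\,\partial_xf_2\,d\mu^b_\Lambda,\qquad f_1,f_2\in C^1_c([0,\infty)^\Lambda).
\]
\end{proposition}

The free energy and the equilibrium slope are
\[
F=F(\beta)=\lim_{|Q|\to\infty}\frac1{|Q|}\log\frac{Z^0_{Q,\beta}}{Z^0_{Q,0}},\qquad p_*=\sqrt{2F},
\]
where $Q$ runs through cubes. One has $F>0$ exactly for $\beta>\beta_c$, where $0<\beta_c<\infty$ for $d=1,2$ \cite{DGZ05,CV00} and $\beta_c=0$ for $d\ge3$ \cite{BDZ00}.

\begin{condition}\label{cond}
The function $g:\R^d\to\R$ is Lipschitz and $g(x)\to-\infty$ as $|x|\to\infty$. The process $\phi^N$ solves \eqref{sde} with zero boundary condition in $\Lambda^N=[-r_N,r_N]^d\cap\Z^d$, where $r_N/N\to\infty$ and $r_N\le N^2$. Its initial value is deterministic and satisfies
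\[
\sup_x\big|N^{-1}\phi^N_0(x)-g_+(x/N)\big|\to0 .
\]
For every $\delta>0$ and all large $N$, we have $\phi_0^N(x)=0$ whenever $g(x/N)\le-\delta$.
\end{condition}

The last requirement says that the wall is dry outside the drop. Set
\[
u^N(t,x)=N^{-1}\phi^N_{N^2t}(\lfloor Nx\rfloor).
\]
We define viscosity solutions through classical barriers and, as in \cite{KP11}, equip a subsolution with a closed set, which here represents the wet region. A \emph{cylinder} is a set $\Q=[t_0,t_1]\times\overline G$ with $0\le t_0<t_1$ and $G\subset\R^d$ bounded and open. Its parabolic boundary is denoted by $\partial_P\Q$.

\begin{definition}\label{defsol}
Let $p\ge0$. A function $w$, smooth near a cylinder $\Q$, is an \emph{upper $p$-barrier} if, in $\Q$,
\[
\partial_tw>\Delta w\ \text{ on }\{w\ge0\},\qquad 0<|\nabla w|<p\ \text{ on }\{w=0\}.
\]
It is a \emph{lower $p$-barrier} if $\partial_tw<\Delta w$ on $\{w\ge0\}$ and $|\nabla w|>p$ on $\{w=0\}$.
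\begin{enumerate}
\item Let $W\subset[0,\infty)\times\R^d$ be closed, with time sections $W_t$, and let $u\ge0$ be bounded, upper semicontinuous and zero outside $W$. Then $(u,W)$ is a \emph{$p$-subsolution} if, for every upper $p$-barrier, $u<w$ on $W\cap\partial_P\Q$ implies $u<w$ on $W\cap\Q$. It is a subsolution \emph{for $g$} if in addition $W_0\subset\{g\ge0\}$ and $u(0,\cdot)\le g_+$.
\item A lower semicontinuous function $v\ge0$ is a \emph{$p$-supersolution} if, for every lower $p$-barrier, $w<v$ on $\partial_P\Q$ implies $w<v$ on $\Q$. It is a supersolution \emph{for $g$} if in addition $v(0,\cdot)\ge g_+$.
\item A continuous function $u$ is a \emph{solution of \eqref{fbp} with datum $g$} if it is a $p_*$-supersolution for $g$ and, with some $W$, a $p_*$-subsolution for $g$.
\end{enumerate}
\end{definition}

Under Condition \ref{cond} the following holds for every $d\ge1$.

\begin{theorem}\label{thm1}
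Let $F(\beta)>0$. Problem \eqref{fbp} with datum $g$ has a smallest solution $u^-$ and a largest solution $u^+$. For every compact set $\mathcal K\subset[0,\infty)\times\R^d$ and every $\eps>0$,
\[
\lim_{N\to\infty}\PP\big(u^--\eps\le u^N\le u^++\eps\ \text{ on }\mathcal K\big)=1 .
\]
In particular, if the solution is unique, then $u^N$ converges to it locally uniformly in probability.
\end{theorem}

\begin{theorem}\label{thm2}
Let $F(\beta)>0$.
\begin{enumerate}
\item For all but countably many $a\in\R$, the solution with datum $g+a$ is unique.
\item The solution with datum $g$ is unique if $r\,g(x/r)>g(x)$ whenever $r>1$ and $g(x)\ge0$. This holds if $g$ is concave and $g(0)>0$.
\item Let $U$ be smooth on $[0,t_1]\times\R^d$, with $U(0,\cdot)=g$ and $\{U\ge0\}$ compact. If $\partial_tU=\Delta U$ on $\{U>0\}$ and $|\nabla U|=p_*$ on $\{U=0\}$, then $u^-=u^+=U_+$ up to time $t_1$.
\end{enumerate}
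\end{theorem}

\begin{theorem}\label{thm3}
Let $F(\beta)=0$, which includes the critical point in dimensions one and two. Then $u^N\to e^{t\Delta}g_+$ locally uniformly in probability.
\end{theorem}

\begin{remark}
The initial slope need not equal $p_*$, and no form of local equilibrium is assumed at time zero. If $u^-\ne u^+$, we do not determine what the dynamics does between the two. The construction in \cite{GV14} allows strictly convex interactions, whereas our proofs use that the interaction is quadratic.
\end{remark}

\section{Sticky dynamics and equilibrium measures}\label{sectools}

Positive constants $c,C$ may change from line to line and may depend on the parameters fixed before them, but not on the scales. We write $\|\cdot\|$ for the maximum norm and w.h.p.\ for ``with probability tending to one as $N\to\infty$''.

\subsection{Monotonicity and comparison with the heat equation}

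We begin with uniqueness in Proposition \ref{propGV}. Up to the exit from a bounded set, the term $\DZ\phi$ can be removed by a Girsanov transformation whose density is a functional of $\phi$. Without this term, Knight's theorem represents the martingale parts of the coordinates as time changes of independent Brownian motions. Each coordinate is recovered from its Brownian motion by reflection and the time change described in \cite{EP14}. Hence the coordinates are independent sticky Brownian motions, and uniqueness follows.

\begin{lemma}\label{lemmono}
Let $U\subset\Lambda$. Let $\phi$ be a solution in $\Lambda$ and $\psi$ a solution in $U$ with boundary condition $b$, such that $\phi_0\le\psi_0$ on $U$. They can be coupled so that $\phi_t\le\psi_t$ on $U$ whenever $\phi\le b$ on $[0,t]\times\partial U$. The same holds with all inequalities reversed.
\end{lemma}

\begin{proof}
Consider the Markov chain with heights in $\delta\N_0$ and jumps of size $\delta$ in which a positive height $\phi(x)$ jumps up at rate $\delta^{-2}+\delta^{-1}\sum_{|y-x|=1}\phi(y)$ and down at rate $\delta^{-2}+2d\delta^{-1}\phi(x)$, while a zero height jumps up at rate $(\beta\delta)^{-1}$. For two such chains let equal heights jump together as often as possible and let unequal heights jump independently. This coupling has the stated property.

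The drifts grow linearly, so the chains have bounded moments and are tight, with continuous limits. Dynkin's formula for $f(\phi(x))$, where $f(0)=f'(0)=0$ and $f''=\one_{[0,2\eps]}$, gives
\[
\EE\int_0^t\one_{\{0<\phi_s(x)\le\eps\}}\,ds\le C_t\,\eps\qquad\text{for }\delta\le\eps .
\]
Thus the indicators in the martingale problem can be approximated by continuous functions uniformly in $\delta$, and every limit solves \eqref{sde}. Using the boundary condition $b+\eps$ for the second chain, the order passes to the limit up to the first time $\sigma$ at which $\phi$ exceeds $b$ on $\partial U$. Now let $\eps\to0$ in the joint law of $(\phi,\sigma,\psi)$. The law of $\psi$ is continuous in $b$ by Girsanov's theorem. For the reversed inequalities use $(b-\eps)_+$.
\end{proof}

In particular, the semigroup $P_t$ of \eqref{sde} preserves increasing functions.

\begin{lemma}\label{lemcorr}
If $f_1,f_2$ are bounded and increasing, then $\mu^b_\Lambda(f_1P_tf_2)\le\mu^b_\Lambda(f_1f_2)$.
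\end{lemma}

\begin{proof}
For $t>0$ the derivative of the left side is $-\E(P_{t/2}f_1,P_{t/2}f_2)$. On each open face of the orthant, elements of $D(\E)$ are locally in $H^{1,2}$, and $\E$ is given by their weak derivatives. For increasing functions these are nonnegative.
\end{proof}

\begin{definition}
A continuous nonnegative path $\phi$ is \emph{$\ell$-regular} on $I\times\Lambda$ if there is a continuous function $\zeta$ on $I\times(\Lambda\cup\partial\Lambda)$ with
\[
|\zeta_t(x)-\zeta_s(y)|\le\ell^{1/4}\big(1+|x-y|+|t-s|^{1/2}\big)^{1/2}
\]
such that $(\partial_t-\DZ)(\phi-\zeta)=0$ at all points of $I\times\Lambda$ at which $\phi>0$.
\end{definition}

\begin{lemma}\label{lemheat}
Let $\phi$ solve \eqref{sde} in $\Lambda$ and let $t_1\ge1$.
\begin{enumerate}
\item Outside an event of probability $C(|\Lambda|t_1)^2e^{-c\sqrt\ell}$, the path is $\ell$-regular on $[0,t_1]\times\Lambda$ and, if $b=0$, satisfies $\phi_t\le e^{t\DZ}\phi_0+C(\ell t_1)^{1/4}$ there.
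\item If $\operatorname{diam}\Lambda\le n$, then outside an event of probability $C|\Lambda|t_1e^{-cr^2/n}$,
\[
\|\phi_t\|\le\|b\|+|\Lambda|e^{-ct/n^2}\|\phi_0\|+r\qquad\text{for all }t\le t_1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d\zeta=\DZ\zeta\,dt+\sqrt2\,\one_\Lambda\,dB$ and $\zeta_0=0$, on $\Z^d$ for (i) and with zero boundary condition on $\partial\Lambda$ for (ii). Then $\phi-\zeta$ solves the lattice heat equation wherever $\phi>0$. If $v\ge0$ solves that equation and dominates the data of $\phi$, the maximum principle gives $\phi-\zeta-v\le\sup|\zeta|$, because this inequality is trivial where $\phi=0$. In (i) the Fourier transform shows that $\zeta_t(x)-\zeta_s(y)$ has variance at most $C(|x-y|+|t-s|^{1/2})$. In (ii) the variance of $\zeta_t(x)$ is bounded by the Green function of $\Lambda$, hence by $Cn$. Gaussian tail bounds on unit time intervals and a union bound finish the proof.
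\end{proof}

\subsection{Local equilibrium}

\begin{lemma}\label{lemmix}
Let $n$ be large, $\operatorname{diam}U\le n$, $b\le n$ and $\phi_0\le e^n$. At time $\exp(n^{d+3})$ the law of the solution in $U$ is within $e^{-n}$ of $\mu_U^b$ in total variation.
\end{lemma}

\begin{proof}
Run an independent stationary copy. By Lemma \ref{lemheat}(ii) and the Gaussian tails of $\mu_U^b$, both copies stay below $3e^n$ up to the given time, except with probability $e^{-2n}$. From any such state, a copy is below $4n$ after time $n^4$ with probability at least $1/2$. From a state below $4n$, independent sticky Brownian motions stay below $8n$ during $[0,1]$ and all vanish at time $1$ with probability at least $\exp(-Cn^{d+2})$. On this event the drift is $O(n)$. By Girsanov's theorem and the Cauchy--Schwarz inequality, the same bound holds for \eqref{sde} with another $C$. Hence in each period of length $n^4+1$ the copies meet in the zero configuration with probability at least $\exp(-Cn^{d+2})$.
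\end{proof}

For the rest of the paper we fix the scales
\[
R=(\log N)^4,\quad L=\big\lfloor R^{1/(30(d+4))}\big\rfloor,\quad T=N^{1/4},\quad \tau_N=N^{1/2},\quad \eps_N=\exp\big(-(\log N)^{3/2}\big),
\]
and take $N$ large.

\begin{lemma}\label{lemloc}
Let $\psi$ be a solution in $\Lambda\subset B_{3R}$ whose initial and boundary values are at most $R^2$. Let $\sigma$ be independent and uniform on $[0,T]$, and let $\nu$ be the law of $\psi_{\sigma+s}$, where $1\le s\le T$. Suppose that the components of $U\subset\Lambda$ have diameter at most $dL^3$, that $0\le b'\le L^3$, and that $A$ is an increasing event depending on the heights in $U$. Then
\[
\nu\big(\{\psi\le b'\text{ on }\partial U\}\cap A\big)\le\mu_U^{b'}(A)+e^{-L}.
\]
The same holds for decreasing $A$ with $\psi\ge b'$ in place of $\psi\le b'$.
\end{lemma}

\begin{proof}
Let $\pi$ be the reversible measure of $\psi$ and $f_t$ the density of $\psi_t$ with respect to $\pi$. By Girsanov's theorem, the law of $\psi_1$ has entropy at most $R^C$ relative to that of independent sticky Brownian motions. At time $1$, a sticky Brownian motion has a bounded density with respect to $dx+\beta\delta_0$, see \cite[Section 3.1]{GV14}. Since $\EE\Ham(\psi_1)$ and the logarithm of the partition function are at most $R^C$, we obtain $\pi(f_1\log f_1)\le R^C$. The entropy dissipation inequality for symmetric Markov semigroups yields
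\[
\int_1^\infty\E(\sqrt{f_t},\sqrt{f_t})\,dt\le R^C .
\]
Let $P^U$ be the semigroup that runs \eqref{sde} in $U$ and freezes the other heights. It is $\pi$-symmetric, and $\pi(k(k-P^U_rk))\le r\,\E(k,k)$ for $k\in D(\E)$. For $k\in C^1_c$ this is the spectral theorem, applied for fixed outer heights, and it extends by density. Writing a difference of values of $f_t$ as a difference of squares, we get from the Cauchy--Schwarz inequality
\[
\|P^U_rf_t-f_t\|_{L^1(\pi)}\le2\big(2r\,\E(\sqrt{f_t},\sqrt{f_t})\big)^{1/2}.
\]
Take $r=\exp((dL^3)^{d+3})=N^{o(1)}$ and average over $t\in[s,s+T]$. Then $\nu$ and $\nu P_r^U$ differ by at most $N^{-1/9}=o(e^{-L})$ in total variation. By Lemma \ref{lemheat}(ii), $\nu(\|\psi\|>3R^2|\Lambda|)\le N^{-1}$. For $\nu P^U_r$ the assertion therefore follows, with error $o(e^{-L})$, from Lemmas \ref{lemmono} and \ref{lemmix} applied to each component of $U$.
\end{proof}

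\subsection{The contact angle in equilibrium}

The measures $\mu_\Lambda^b(\,\cdot\mid\phi\ge\eta)$ satisfy the FKG inequality and increase stochastically with $b$ and $\eta$, by \cite{Pr74}. Let $Z^b_{\Lambda,\mathrm G}=\int_{\R^\Lambda}e^{-\Ham}d\phi$ be the partition function of the free field. Recall that $|\Lambda|^{-1}\log Z^0_{\Lambda,\mathrm G}$ has the same limit along all van Hove sequences. We use two further facts.

\begin{itemize}
\item[(A)] Raising a height from $0$ to a value in $(0,1]$ increases $\Ham$ by at most $d$, since the neighbours are nonnegative. In upper bounds, $\beta\delta_0$ may thus be replaced by $\beta e^d\one_{(0,1]}(s)\,ds$.
\item[(B)] Let $\operatorname{diam}U\le Cn$ and let $H$ be lattice harmonic in $U$, with $H\ge b$ on $\partial U$ and $H\ge\eta\ge0$ in $U$. Then $\mu^b_U(\phi\le H+2\eps n\mid\phi\ge\eta)\ge1-e^{-c(\eps)n}$ for large $n$. Indeed, raise $b$ to $H+\eps n$ and condition on $\phi>\eta$. This gives a free field with variances $O(n)$, conditioned on an event of probability at least $1/2$.
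\end{itemize}

\begin{lemma}\label{lemcell}
The limit $F$ exists. As the side length $m$ of a cube $Q$ tends to infinity,
\[
Z^0_{Q,0}=e^{-o(|Q|)}Z^0_{Q,\mathrm G},\qquad \sup_{b\ge0}Z^b_{Q,\beta}/Z^b_{Q,\mathrm G}\le e^{(F+o(1))|Q|}.
\]
For fixed $Q$, we have $Z^b_{Q,0}/Z^b_{Q,\beta}=\mu^b_Q(\phi>0\text{ on }Q)\to1$ as $\|b\|\to\infty$.
\end{lemma}

\begin{proof}
We have $\partial_\beta\log Z^b_{Q,\beta}=\sum_x\beta^{-1}\mu_Q^b(\phi(x)=0)$. The summands are bounded, decrease with $b$ and, for $b=0$, decrease with $Q$. Hence $F$ exists and $Z^b_{Q,\beta}/Z^b_{Q,0}\le Z^0_{Q,\beta}/Z^0_{Q,0}$. Since $Z^b_{Q,0}\le Z^b_{Q,\mathrm G}$, the second bound follows.

Let $\mathbf P$ be the free field with zero boundary condition and $k=m^{-1/4}\operatorname{dist}(\cdot,Q^c)$. The variances are $O(m)$, so FKG gives $\mathbf P(\phi+k\ge0)=e^{-o(|Q|)}$. Moreover $\mathbf P(\phi+k\ge0)^2\le e^{2\Ham(k)}\mathbf P(\phi\ge0)$ and $\Ham(k)=o(|Q|)$. This proves the first relation. The last statement follows from (A), because the harmonic extension of $b$ tends to infinity at every site of $Q$.
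\end{proof}

Put $\Gamma(r)=\int_1^{r\vee\frac12}s^{1-d}ds$. Throughout we treat two cases in parallel:
\begin{equation}\label{cases}
\begin{aligned}
&\text{\emph{upper case}:}&&0<q<p_*,&&h(x)=q\,\Gamma(|x|),&&D=B_{1+\theta};\\
&\text{\emph{lower case}:}&&q>p_*,&&h(x)=-q\,\Gamma(|x|),&&D=\{1-\theta<|x|<2\}.
\end{aligned}
\end{equation}
Thus $h_+$ describes a dry hole whose slope is too small, or a drop whose slope is too large. Write $h_n(x)=nh(x/n)$. The next result rests on the variational principle known from \cite{FSa04,BCF15}. We need it in the maximum norm and give a direct proof.

\begin{proposition}\label{propstatic}
Fix $q$, a sufficiently small $\theta>0$, $0\le a\le\theta^2$ and $\eps>0$. There are $M,c>0$ such that for large $n$ each of the following holds with probability at least $1-e^{-c\sqrt n}$.
\begin{enumerate}
\item In the upper case let $f=h_n+an$ and $\Lambda=D_n$. Let $\eta=\eta_n\ge f_+$ be such that, with $J=\{\eta\ne f_+\}$, we have $\max_J\eta=o(n)$ and $\sum_J(1+\eta^2)=o(n^d)$. Under $\mu_\Lambda^f(\,\cdot\mid\phi\ge\eta)$,
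\[
\phi\le f_++\eps n\qquad\text{and}\qquad\#\{f<0,\ \phi>M\}\le\eps n^d .
\]
\item In the lower case let $f=h_n-an$ and $\Lambda=D_n\cap\{f>0\}$. Under $\mu_\Lambda^{f_+}$ we have $|\phi-f|\le\eps n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu=\mu^f_\Lambda(\,\cdot\mid\phi\ge f_+)$ in (i) and $\mu=\mu_\Lambda^{f_+}$ in (ii). Put $\Lambda_-=\Lambda\cap\{f<0\}$, which is empty in (ii). Note that $\DZ f=O(n^{-2})$ for $|x|>2n/3$.

\emph{Step 1: coarse graining.} Fix $\delta>0$ and choose $m$ and then $M_0\ge1$ large. Remove from $\Z^d$ all sites having a coordinate in $m\Z$. A remaining component $Q$ with $Q\cup\partial Q\subset\Lambda$ is a \emph{cell}. The rest $\Sigma$ of $\Lambda$ has at most $Cn^d/m$ sites. A cell is \emph{low} if $\phi\le M_0$ on its boundary. For a union of cells $S$, let $\phi^S$ minimize $\Ham$ on the convex set $C_S=\{\phi\in\R^\Lambda:\phi\le M_0\text{ on }\partial S\}$. We claim that
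\begin{equation}\label{coarse}
\mu(\text{the union of the low cells is }S)\le\exp\Big(F(|S|-|\Lambda_-|)-\Ham(\phi^S)+\Ham(f_+)+\delta n^d\Big).
\end{equation}
To bound the weight of this event, drop the constraint $\phi\ge f_+$, use (A) on $\Sigma$ and integrate over the cells. By Lemma \ref{lemcell}, a low cell contributes at most $e^{(F+o_m(1))|Q|}$ times its Gaussian partition function, and any other cell at most twice that function. The remaining Gaussian integral over $C_S$ is at most $Z^0_{\Lambda,\mathrm G}e^{-\Ham(\phi^S)}$, since $\Ham(\phi)\ge\Ham(\phi^S)+\Ham(\phi-\phi^S)$ on $C_S$.

To bound the total weight from below, keep only $\phi=f_++\xi$ with $\xi\ge0$ and $0<\xi\le1$ on $\Sigma$. As $\DZ f_+\ge-C/n$,
\[
\Ham(\phi)\le\Ham(f_+)+\sum_Q\Ham(\xi\one_Q)+d|\Sigma|+\frac Cn\sum_x\xi(x).
\]
As $n\to\infty$, a cell in $\Lambda_-$ contributes $Z^0_{Q,\beta}-o(1)$ and any other cell at least $Z^0_{Q,0}-o(1)$. By Lemma \ref{lemcell} the total weight is at least $Z^0_{\Lambda,\mathrm G}\exp(F|\Lambda_-|-\Ham(f_+)-\delta n^d/2)$. This proves \eqref{coarse}.

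\emph{Step 2: the energy.} The function $\phi^S$ is harmonic in the cells and at most $\max f$. Hence $v=(\phi^S-M_0)_+$ vanishes on $S\cup\partial S$ and satisfies $\Ham(v)\le\Ham(\phi^S)$ and $v\le C\theta n$. On $\partial\Lambda$ we have $v-f=O(1)$. In (ii), summation by parts gives
\[
\Ham(v)=\Ham(f)+\Ham(v-f)+O(n^{d-1})\ge\Ham(f_+)+\tfrac12q^2|S|-O(n^{d-1}).
\]
In (i), replace $f$ on the ball $\{f<0\}$ by the radial quadratic function that makes it $C^1$. The resulting function $\tilde f$ satisfies $f_+=\tilde f+\tilde f_-$, and on that ball $|\nabla\tilde f|\le q+C\theta$ and $|\DZ\tilde f|\le C/n$. With $k=v-f_+$,
\begin{align*}
\Ham(v)-\Ham(f_+)&=\big[\Ham(k)+\langle\nabla\tilde f_-,\nabla k\rangle\big]+\langle\nabla\tilde f,\nabla k\rangle\\
&\ge-\big(\tfrac12q^2+C\theta\big)|\Lambda_-\setminus S|-O(n^{d-1}).
\end{align*}
For the bracket we completed the square on each edge with $\nabla k\ne0$. For the last term we summed by parts and used $0\le k\le C\theta n\one_{S^c}$ on $\Lambda_-$. Here $C$ depends only on $d$ and $q$, and we take $\theta$ so small that $\frac12q^2+C\theta<F$. The constraint $\phi\ge f_+$ forces $|S\setminus\Lambda_-|=O(n^{d-1})$.

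There are at most $e^{\delta n^d}$ sets $S$. By \eqref{coarse}, except with probability $e^{-cn^d}$, we have $|\Lambda_-\setminus S|\le C\delta n^d$ in (i) and $|S|\le C\delta n^d$ in (ii), with $C$ independent of $\delta$. Given the heights on $\Sigma$, the cells are independent. With probability at least $1-\delta$, a low cell in $\Lambda_-$ has all its heights below a suitable $M$, and a cell that is not low has no zero. By Hoeffding's inequality, except with probability $e^{-cn^d}$,
\begin{equation}\label{weak}
\#\{f<0,\ \phi>M\}\le C\delta n^d\ \text{ in (i)},\qquad\#\{\phi=0\}\le C\delta n^d\ \text{ in (ii)}.
\end{equation}

\emph{Step 3: proof of (i).} By FKG, $\mu(\phi\ge\eta)\ge\prod_Je^{-C(1+\eta^2)}=e^{-o(n^d)}$. So \eqref{weak} survives conditioning on $\phi\ge\eta$. By (B), $\phi\le Cn$. Let $B_{3\eps n}(x)\subset\Lambda_-$. For some integer $r\in[\eps n,2\eps n]$, at most $C\delta n^{d-1}/\eps$ sites of $\partial B_r(x)$ have height above $M$. Seen from $x$, each site of $\partial B_r(x)$ has harmonic measure at most $Cr^{1-d}$ \cite[Lemma 1.7.4]{Law91}. Apply (B) to all these balls, with $H$ equal to the harmonic extension of $\phi$ plus $\max_J\eta$. For $\delta$ small this gives $\phi(x)\le3\eps n$. Finally apply (B) in $\Lambda\cap\{f>-C_1\eps n\}$ with $H=f+C_2\eps n+O(1)$ and suitable $C_1,C_2$. We obtain $\phi\le f_++C\eps n$, and $\eps$ was arbitrary.

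\emph{Step 4: proof of (ii).} Let $\alpha_j=2^{-j}C\delta$, $k_0=0$, $k_{j+1}=k_j+n\alpha_j^{1/(4d)}$ and $A_j=\{\phi=0,\ f>k_j\}$. For $A'\subset\{f\le k_j\}$ and $A\subset\{f>k_j\}$, (A) and FKG give
\[
\mu(\{\phi=0\}=A'\cup A)\le C^{|A|}\,\mu(\{\phi=0\}=A')\ \mathbf P'(\phi\le1\text{ on }A),
\]
where $\mathbf P'$ is the free field pinned to zero on $A'$. By the maximum principle its mean is at least $f-k_j-C$. Its covariance is bounded by the Green function $G_\Lambda$. For every set $E$,
\[
\sum_{y\in E}G_\Lambda(x,y)\le C\int_0^{n^2}\min\big(1,|E|t^{-d/2}\big)\,dt\le Cn|E|^{1/d}.
\]
So the average of the field over $E=A\cap\{f>k_{j+1}\}$ has variance at most $Cn|E|^{1/d-1}$. Summing over $A$ and $A'$, we get for $\alpha_jn^d\ge1$ and small $\delta$
\[
\mu\big(|A_j|\le\alpha_jn^d,\ |A_{j+1}|>\alpha_{j+1}n^d\big)\le\exp\Big(Cn^d\alpha_j\log\tfrac1{\alpha_j}-cn^d\alpha_j^{1-1/(2d)}\Big)\le e^{-c\sqrt n}.
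\]
Starting from \eqref{weak}, we find that $A_j$ is empty after $O(\log n)$ steps. For small $\delta$ all $k_j$ are below $\eps n/2$. Given such a zero set, $\phi$ dominates a free field with mean at least $f-\eps n/2-C$ and variances $O(n)$. This gives the lower bound. The upper bound is (B).
\end{proof}

\section{Construction of the hydrodynamic limit}\label{seclimit}

Let $0<p<p_*$ in the upper case and $p>p_*$ in the lower case. To $p$ we attach parameters $q,\theta,\lambda,\kappa$ as follows. Choose $q$ strictly between $p$ and $p_*$. Choose $\theta<1/4$ so small that Proposition \ref{propstatic} applies and that there is $\lambda$ with
\[
p\theta<\lambda<q\,\Gamma(1+\theta),\qquad\text{respectively}\qquad-q\,\Gamma(1-\theta)<\lambda<p\theta .
\]
Finally choose $0<\kappa<(q\wedge\theta)/4$ with
\begin{equation}\label{kappa}
(1+\kappa)p(\theta+4\kappa)+\kappa\le\lambda,\qquad\text{respectively}\qquad(1-\kappa)p(\theta-4\kappa)-\kappa\ge\lambda .
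\end{equation}
Signs $\pm$ refer to the upper and the lower case, in this order.

We shall often use radial barriers built from $E_\gamma(s)=(e^{\gamma s}-1)/\gamma$. If $w=p_1E_\gamma(s)$ with $s=\pm(|x-z|-\rho(t))$ and $p_1>0$, then $|\nabla w|=p_1$ on $\{w=0\}$ and
\begin{equation}\label{radial}
(\partial_t-\Delta)w=-p_1e^{\gamma s}\Big(\gamma\pm\dot\rho\pm\frac{d-1}{|x-z|}\Big).
\end{equation}
Singularities lying in $\{w<0\}$ are smoothed out without mention.

\subsection{A deterministic barrier lemma}

At scale $\ell$, define for $z\in\Z^d$ a hypothesis $\Hy(z)$ and a conclusion $\Co(z)$ by
\[
\begin{array}{lll}
&\Hy(z)&\Co(z)\\[2pt]
\text{upper case:}&\phi\le\lambda\ell\ \text{ on }B_{(1+\theta)\ell+3}(z),\quad&\phi<\kappa\ell\ \text{ on }B_{(1-\kappa)\ell}(z),\\[2pt]
\text{lower case:}&\phi\ge\lambda\ell\ \text{ on }B_{(1-\theta)\ell+3}(z),&\phi>\kappa^2\ell\ \text{ on }B_{(1-\kappa)\ell}(z)\setminus B_{(1-2\kappa)\ell}(z).
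\end{array}
\]
In equilibrium, $\Hy(z)$ makes $\Co(z)$ very likely. Out of equilibrium we must keep track of the places where this implication is available.

\begin{definition}
A \emph{marking} of a path $\phi$ at scale $\ell$ with step $\tau$ is a set of points $(t,z)\in\tau\N_0\times\Z^d$ such that for every marked point the following holds.
\begin{itemize}
\item[(M1)] If $s\in[t,t+\tau]$ and $\Hy(z)$ holds during $[t,s]$, then $\Co(z)$ holds at time $s$.
\item[(M2)] If $\Hy(z)$ holds during $[t,t+\tau]$, then $(t+\tau,z')$ is marked for all $|z'-z|\le1$.
\end{itemize}
\end{definition}

Let $w$ be an upper, respectively lower, $p$-barrier on $[0,t_1]\times\overline G$. Put $I=[0,t_1n^2]$ and
\[
y(t,x)=nw(t/n^2,x/n),\qquad k(s)=\kappa\ell^{1/4}(s+\ell)^{3/4}.
\]
Let $\Psi=y_++k(y_+)$ in the upper case and $\Psi=y-k(y_+)$ in the lower case. Call $(t,z)\in\tau\N_0\times\Z^d$ \emph{deep} if $\pm y(t,\cdot)\le0$ on the Euclidean ball $B_{(1-3\kappa)\ell}(z)$. Finally let
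\[
\mathcal P=(\{0\}\times G_n)\cup\big(I\times\{x\notin G_n:\operatorname{dist}(x,G_n)\le4\ell\}\big).
\]

\begin{lemma}\label{lembarrier}
There is $K$, depending only on $w$, its cylinder and the parameters, such that the following holds for $\ell\ge K$ and $n\ge K(\ell+\tau)$. Let $\phi$ be $\ell$-regular on $I\times G_n$ and carry a marking. Suppose that all deep points of $\mathcal P$ are marked and that on $\mathcal P$
\[
\phi<y_++\kappa\ell,\qquad\text{respectively}\qquad\phi\ge y .
\]
Then $\pm(\Psi-\phi)>0$ on $I\times G_n$, and all deep points of $I\times G_n$ are marked. Property \emph{(M1)} is needed only at points with $\operatorname{dist}(z,G_n)\le\ell$ and $y(t,z)\le K\ell$.
\end{lemma}

\begin{proof}
We have $|\partial_ty|+|D^2y|\le C/n$. Where $|y|\le C\ell$, we have $c\le|\nabla y|\le p$, respectively $|\nabla y|\ge p$. For large $K$, the gradient is therefore almost constant on balls of radius $3\ell$, and $y$ changes by at most $C/K$ in time $\tau$. This yields three facts.
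\begin{itemize}
\item[(a)] If $(t,z)$ is deep, then $\Psi$ satisfies $\Hy(z)$ during $[t,t+\tau]$. Indeed, on the ball in $\Hy(z)$ we have $y\le p(\theta+4\kappa)\ell$, respectively $y\ge p(\theta-4\kappa)\ell$. Now use $k(s)\le\kappa(s+\ell)$ and \eqref{kappa}.
\item[(b)] If $(t+\tau,z')$ is deep, then so is $(t,z)$ for some $|z-z'|\le1$. Indeed, if $z=z'$ fails, one step in a suitable coordinate direction lowers $\pm y$ on the whole ball by a positive constant.
\item[(c)] Let $s\in[t,t+\tau]$ with $t\in\tau\N_0$. Suppose that $y(s,x)\le c_0\ell$ for a small constant $c_0$, respectively that $0\le\Psi(s,x)\le\kappa^2\ell$. Then $x$ lies in the set occurring in $\Co(z)$ for some deep $(t,z)$. In the upper case take $z=x$ if this point is deep. Otherwise move from $x$ by $(1-\frac32\kappa)\ell$ in the direction of $\mp\nabla y$ and round.
\end{itemize}
Suppose that $\phi=\Psi$ for the first time at $(t^*,x^*)\in I\times G_n$. By (a), (b), (M2) and induction, all deep points up to time $t^*$ are marked. By (a), (c) and (M1), we must have $y(t^*,x^*)>c_0\ell$, respectively $\Psi(t^*,x^*)>\kappa^2\ell$. In both cases $y^*:=y(t^*,x^*)\ge c\ell$ and $\Psi(t^*,x^*)\ge cy^*$.

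Let $r=c_1y^*$ with $c_1$ small. Let $\mathcal C$ consist of the points of $I\times(G_n\cup\partial G_n)$ with $|x-x^*|\le r$ and $t^*-r^2\le t\le t^*$. On $\mathcal C$, both $y$ and $\Psi$ are comparable to $r$. There
\[
\pm(\partial_t-\Delta)\Psi=\pm(1\pm k')(\partial_t-\Delta)y+|k''||\nabla y|^2\ge c\,(n^{-1}+|k''|),
\]
because $|\nabla y|\ge c$ unless $y\ge cn$, in which case $|k''|\le C/n$. The third derivatives of $\Psi$ are bounded by $C\ell^{-1}(n^{-1}+|k''|)$. Hence $\pm(\partial_t-\DZ)\Psi\ge c\ell^{1/4}r^{-5/4}$ on $\mathcal C$.

Subtract a constant from $\zeta$ so that $\zeta_{t^*}(x^*)=0$, and put
\[
\alpha=c_2\ell^{1/4}r^{3/4},\qquad\chi=1-\frac{|x-x^*|^2+t^*-t}{r^2},\qquad\Phi=\pm(\phi-\zeta-\Psi)+\alpha\chi ,
\]
with $c_2$ small. For large $K$ we have $|\zeta|\le C\ell^{1/4}r^{1/2}\le\alpha/3$ on $\mathcal C$. The maximum of $\Phi$ on $\mathcal C$ is at least $\Phi(t^*,x^*)=\alpha$. At a maximum point we thus have $\chi\ge2/3$ and $|\phi-\Psi|\le\alpha/3$, and in particular $\phi>0$. This point is not in $\mathcal P$, since $|\phi-\Psi|\ge k(y)-k(0)\ge c\ell^{1/4}r^{3/4}$ on $\mathcal P\cap\mathcal C$. Consequently, at this point,
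\[
0\le(\partial_t-\DZ)\Phi\le-c\ell^{1/4}r^{-5/4}+(2d+1)\alpha r^{-2}<0 .
\]
So $t^*$ does not exist, and the induction marks all deep points.
\end{proof}

As a first application we show that a region which is mostly dry is completely dry.

\begin{lemma}\label{lemseed}
Consider the upper case. For every $A>0$ there is $\vartheta>0$ such that the following holds for large $\ell$ and $r\ge\ell^2$. Let $\phi$ be $\ell$-regular on $\mathcal C=[t-r^2,t+r^2]\times B_r(x)$, and let $\Hy(z)$ imply $\Co(z)$ at all points of $\mathcal C$. If $\phi\le Ar$ on $\mathcal C$ and $\{\phi>\sqrt\ell\}$ fills at most a fraction $\vartheta$ of $\mathcal C$, then $\phi_t(x)<\kappa\ell$.
\end{lemma}

\begin{proof}
By the Hardy--Littlewood maximal inequality for parabolic cylinders, there is $(t_0,z)$ with $|z-x|\le r/100$ and $r/50\le\sqrt{t-t_0}\le r/20$ such that $\{\phi>\sqrt\ell\}$ fills at most a fraction $C\vartheta$ of $\mathcal C_\rho=[t_0-\rho^2,t_0+\rho^2]\times B_\rho(z)$ for all $\ell\le\rho\le r/2$. Let $M(\rho)=\max_{\mathcal C_\rho}\phi$. On $\mathcal C_\rho$ the function
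\[
\big(\phi-\zeta+\zeta_{t_0}(z)-C\ell^{1/4}\rho^{1/2}\big)_+
\]
vanishes where $\phi\le\sqrt\ell$ and is a subsolution of the lattice heat equation. By the mean value inequality (see \cite{De99}), its maximum on $\mathcal C_{\rho/2}$ is at most $C$ times its quadratic mean on $\mathcal C_\rho$. Thus $M(\rho/2)\le C\sqrt\vartheta\,M(\rho)+C\ell^{1/4}\rho^{1/2}$. For small $\vartheta$, iteration gives
\begin{equation}\label{cone}
M(\rho)\le CA\sqrt\vartheta\,\rho^2/r+C\ell^{1/4}\rho^{1/2},\qquad\ell\le\rho\le r/4 .
\end{equation}
By \eqref{radial}, $\frac p2E_{-2d}(|\xi|-s/2)$ is an upper $p$-barrier for $1\le s\le4$, $|\xi|\le3$. It is bounded below by a positive constant for $|\xi|\ge3$, and also for $s=1$, $|\xi|\ge1$. Apply Lemma \ref{lembarrier} with $\tau=1$ and all points marked. In view of \eqref{cone}, for $2K\ell\le n\le r/20$ we obtain: if $\phi<\kappa\ell$ on $B_n(z)$ at time $t_0+n^2$, then $\phi<\kappa\ell$ on $B_{2n}(z)$ at time $t_0+4n^2$. For $n\le4K\ell$ the premise holds by \eqref{cone}. By induction it holds for $n=\sqrt{t-t_0}$.
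\end{proof}

\subsection{A marking for the wetting dynamics}

Fix $p$ and its parameters. Fix also $p'$ strictly between $q$ and $p_*$, with parameters $q',\theta',\lambda',\kappa'$. We use $\Hy,\Co$ at scale $R$ and the primed versions $\Hy',\Co'$ at scale $L$. Choose $\eps>0$ small and then $\vartheta_0>0$ small, depending only on these parameters.

In this subsection $\Lambda=D_R$, with $h$ and $D$ from \eqref{cases}, and $\psi$ is the solution in $\Lambda$ that equals $(h_R)_+$ outside $\Lambda$. Define
\[
\A=\begin{cases}\big\{\psi\le(h_R+\eps R)_++\eps R,\ \ \#\{h_R<-\eps R,\ \psi>\sqrt L\}\le\vartheta_0R^d\big\}&\text{(upper case)},\\[2pt]
\{\psi\ge h_R-3\eps R\}&\text{(lower case)},\end{cases}
\]
and
\[
V(\xi)=\EE_\xi\int_0^\infty e^{-t/N}\one_{\{\psi_t\notin\A\}}\,dt,\qquad V_z(\phi)=V\big(\phi(z+\cdot)|_\Lambda\big).
\]
The function $V$ is increasing in the upper case and decreasing in the lower case. By the Markov property,
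\begin{equation}\label{excessive}
\EE_\xi V(\psi_s)\le e^{s/N}V(\xi).
\end{equation}
Small values of $V$ mean that the hole, or the drop, will last for a long time. We first exhibit configurations with this property.

\begin{lemma}\label{lemgood}
In the upper case let $U$ be the set of sites in $\{h_R+\eps R<0\}$ with no coordinate in $L^3\Z$. Put $\eta=0$ on $U$ and $\eta=(h_R+\eps R)\vee L$ elsewhere. If $\xi$ equals $\eta$ outside $U$ and has law $\mu_U^\eta$ on $U$, then $\EE V(\xi)\le\eps_N^3$. In particular $V(0)\le\eps_N^3$. In the lower case, $V(\xi)\le\eps_N^3$ whenever $\xi\ge h_R-\eps R$.
\end{lemma}

\begin{proof}
In the upper case the law of $\xi$ is dominated by $\pi'=\mu_\Lambda^{h_R}(\,\cdot\mid\phi\ge\eta)$. Lemma \ref{lemcorr} gives $\pi'(P_t\one_{\A^c})\le\pi'(\A^c)$. The function $\eta$ differs from $(h_R+\eps R)_+$ at $O(R^d/L^3+LR^{d-1})$ sites, where it equals $L$. After raising the boundary condition by $\eps R$, Proposition \ref{propstatic}(i) gives $\pi'(\A^c)\le e^{-c\sqrt R}$.

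In the lower case, compare $\psi$ with the solution in $\Lambda\cap\{h_R>2\eps R\}$ with boundary condition $(h_R-2\eps R)_+$. Start the latter from equilibrium conditioned to lie below $h_R-\eps R$, an event of probability at least $1/2$. At all times its law is bounded by twice the equilibrium measure. Lemma \ref{lemmono} and Proposition \ref{propstatic}(ii) give $\PP_\xi(\psi_t\notin\A)\le2e^{-c\sqrt R}$. In both cases we conclude from $2Ne^{-c\sqrt R}\le\eps_N^3$.
\end{proof}

The next lemma is the central step. It shows that a weak bound on $V$ improves itself and spreads to the neighbouring sites. Put $\mathcal T=\{\phi:V_z(\phi)\le\eps_N^2\text{ for all }|z|\le1\}$.

\begin{lemma}\label{lemrenew}
If $\xi\le R^2$ and $V(\xi)\le1$, then with probability at least $1/2$ the process $\psi$ started from $\xi$ spends at least one unit of time in $\mathcal T$ before time $2T$.
\end{lemma}

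\begin{proof}
Let $\sigma$ be as in Lemma \ref{lemloc} and consider the window $[\sigma+1,\sigma+R^3]$. All estimates below are uniform in $\xi$. Call a time \emph{bad} if $\psi\notin\A$, or if for some $z$ with $B_{3L}(z)\subset\Lambda$ the hypothesis $\Hy'(z)$ holds up to an error $1$ while $\Co'(z)$ does not hold with a margin $1$. Apply Lemma \ref{lemloc} and Proposition \ref{propstatic} with $n=L$, $a=0$, $\eta=f_+$ and the primed parameters. Together with $V(\xi)\le1$, they show that the expected measure of the bad times in the window is at most $R^C(e^{-c\sqrt L}+T^{-1})$. So this measure is w.h.p.\ less than $R^{-3}$.

By the bound on $\phi-\zeta-v$ in the proof of Lemma \ref{lemheat}, w.h.p.\ $\psi\le2R^2$. The drift is then $O(R^2)$, and w.h.p.\ no height changes by more than $1$ in any subinterval of length $R^{-3}$. Consequently, w.h.p.\ and throughout the window:
\begin{itemize}
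\item $\psi$ is $L$-regular;
\item $\Hy'(z)$ implies $\Co'(z)$ for all $z$ as above;
\item the pointwise bound in $\A$ holds up to an error $1$.
\end{itemize}
In the upper case, Lemma \ref{lemseed} with $\ell=L$ and $r=c\eps R$ shows that, if $\vartheta_0$ is small, then also $\psi<\kappa'L$ on $\{h_R\le-4\eps R\}$ at time $\sigma+R^2$.

Choose $\delta>0$ with $\delta h^2\le\eps/4$ on $B_3$. Let $a(t)$ decrease linearly from $8\eps$ to $\eps/2$ on $[0,t_1]$, and put
\[
w=h\pm\big(a(t)-\delta h^2\big),\qquad G=D,\quad\text{respectively}\quad G=\{1-\theta<|x|<3/2\}.
\]
On $\{w\ge0\}$ we have $(\partial_t-\Delta)w=\pm(\dot a+2\delta|\nabla h|^2)$, and on $\{w=0\}$ we have $|\nabla w|=q+O(\eps)$. Thus $w$ is an upper, respectively lower, $p'$-barrier if $t_1$ is a large constant. Apply Lemma \ref{lembarrier} from time $\sigma+R^2$ on, with $n=R$, $\ell=L$, $\tau=1$ and all points marked. Its hypothesis at the initial time has just been checked. On the lateral part of $\mathcal P$ it holds because there either $\psi=h_R$ or, in the lower case, $y<0$. With $s=(1+t_1)R^2$ we obtain, w.h.p.\ and for all $|z|\le1$, that on $\Lambda+z$
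\[
\psi_{\sigma+s}\le\big(h_R(\cdot-z)+\eps R\big)\vee L,\qquad\text{respectively}\qquad\psi_{\sigma+s}\ge h_R(\cdot-z)-\eps R .
\]
In the lower case, Lemma \ref{lemgood} gives $\psi_{\sigma+s}\in\mathcal T$. In the upper case $\psi_{\sigma+s}\le\eta(\cdot-z)$ outside $U+z$. Raise these heights to $\eta(\cdot-z)$. The event that $V_z$ then exceeds $\eps_N^2$ is increasing and depends only on the heights in $U+z$. By Lemmas \ref{lemloc} and \ref{lemgood}, it occurs together with the last display with probability at most $\eps_N+e^{-L}$.

In both cases $\psi_{\sigma+s}\in\mathcal T$ w.h.p. Since $\sigma$ is uniform on $[0,T]$, the assertion follows.
\end{proof}

\begin{proposition}\label{propmark}
Mark $(t,z)\in\tau_N\N_0\times\Z^d$ if $V_z(\phi^N_t)\le\eps_N$. Then w.h.p.\ $\phi^N$ is $R$-regular on $[0,N^3]\times\Lambda^N$, and \emph{(M1)}, \emph{(M2)} hold at scale $R$ for all $t\le N^3$ and all $z$ with $B_{3R}(z)\subset\Lambda^N$.
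\end{proposition}

\begin{proof}
Write $\phi=\phi^N$. By Lemma \ref{lemheat}(i), w.h.p.\ $\phi$ is $R$-regular and bounded by $CN$ up to time $2N^3$. Then w.h.p.\ no height changes by more than $1$ in time $N^{-2}$. It suffices to show that, on these events, (M1) and (M2) fail at a given point with probability at most $N\eps_N$.

Shift this point to $(0,0)$ and condition on $\phi_0\le CN$ with $V(\phi_0)\le\eps_N$. Start $\psi$ from $\phi_0|_\Lambda$. By the choice of $\lambda$, the hypothesis $\Hy(0)$ implies the boundary inequality in Lemma \ref{lemmono} for each of the domains $\Lambda+z$, $|z|\le1$, and it does so even if it only holds up to an error $1$. Thus $\pm(\psi-\phi)\ge0$ on $\Lambda\cup\partial\Lambda$ as long as $\Hy(0)$ holds, and for a further time $N^{-2}$.

Except with probability $CN^2\eps_N$, the process $\psi$ spends less than $N^{-2}$ units of time outside $\A$ before time $2\tau_N$. For small $\eps$, the event $\A$ implies $\Co(0)$ with a margin $1$. This gives (M1) with failure probability $CN^2\eps_N$, which is as good for the union bound.

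By \eqref{excessive} and Lemma \ref{lemheat}(ii), except with probability $C\tau_N\eps_N$ we have $V(\psi_{2jT})\le1$ and $\psi_{2jT}\le R^2$ for all $1\le j\le\tau_N/(4T)$. Apply Lemma \ref{lemrenew} at these times. Except with probability $C\tau_N\eps_N$, the process $\psi$ spends one unit of time in $\mathcal T$ before $\tau_N$. If $\Hy(0)$ holds during $[0,\tau_N]$, then so does $\phi$, by the monotonicity of $V$. For fixed $s\le\tau_N$ and $|z|\le1$, the Markov property, Lemma \ref{lemmono} in $\Lambda+z$ and \eqref{excessive} give
\[
\PP\big(\phi_s\in\mathcal T,\ \Hy(0)\text{ holds during }[s,\tau_N],\ V_z(\phi_{\tau_N})>\eps_N\big)\le e\,\eps_N .
\]
Integration over $s$ shows that (M2) fails with probability at most $C\tau_N\eps_N$. There are only polynomially many points $(t,z)$, while $\eps_N$ decays faster than every power of $N$.
\end{proof}

\subsection{The comparison principle}

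Testing with positive barriers shows that a subsolution is subcaloric for $t>0$ and that a supersolution is supercaloric where it is positive, both in the viscosity sense. We also need two short time bounds.

\begin{itemize}
\item[(S1)] Let $(u,W)$ be a $p$-subsolution, $p>0$. If $W_t\cap\overline B_r(z)=\emptyset$, then $W_s\cap B_{r/4}(z)=\emptyset$ for $t\le s\le t+s_0$, where $s_0>0$ depends only on $r$, a lower bound for $p$ and an upper bound for $u$. To see this, use the upper barrier $\frac p2E_\gamma(|x-z|-\rho(s))$ on $B_r(z)$. Here $\gamma$ is so large that $\frac p2E_\gamma(r/2)>\sup u$, and $\rho$ decreases from $r/2$ to $r/4$ at speed $\gamma+4d/r$.
\item[(S2)] The function $m-A(|x-z|^2+3d(s-t))$, $A>0$, is a lower $p$-barrier as long as $4A(m-3dA(s-t))>p^2$. In particular, a supersolution that exceeds $m>0$ on $\overline B_r(z)$ at time $t$ exceeds $m/2$ near $z$ for a further time depending only on $m,r,p$.
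\end{itemize}

The following is a version of the comparison principle of \cite{Ki03}. We prove it in the form required by Definition \ref{defsol}.

\begin{proposition}\label{propcomp}
Let $(u,W)$ be a $p$-subsolution with $W_0$ compact, and let $v$ be a $p_0$-supersolution, where $p_0<p$. If $u(0,\cdot)<v(0,\cdot)$ on $W_0$, then $u\le v$.
\end{proposition}

\begin{proof}
By (S1), $W$ is compact over bounded time intervals. By semicontinuity there is $\delta>0$ such that
\begin{equation}\label{sep}
u(t,x)<v(s,y)\qquad\text{if }(t,x)\in W,\quad t,s\le\delta,\quad|x-y|\le\delta .
\end{equation}
Let $Z=\{v=0\}$. Consider a translate of $v$ by at most $\delta$ in time and in space. By \eqref{sep} and the maximum principle for the heat equation, it dominates $u$ for as long as it is positive on $W$. So it suffices to show that $W\cap Z=\emptyset$.

Suppose that these sets first meet at $(t^*,x^*)$. We claim that $\liminf_{t\uparrow t^*}\operatorname{dist}(W_t,Z_t)=0$. By (S1), $\operatorname{dist}(x^*,W_t)\to0$ as $t\uparrow t^*$. If the claim failed, $v$ would be positive, hence supercaloric, on some set $[t^*-r,t^*)\times B_r(x^*)$. It would then be bounded away from zero on $[t^*-r,t^*)\times B_{r/2}(x^*)$, and (S2) would give $v(t^*,x^*)>0$.

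Choose $\bar t<t^*$ with $\operatorname{dist}(W_{\bar t},Z_{\bar t})<\delta$. For large $K$ minimize $|x-y|+K|t-s|$ over $(t,x)\in W$ and $(s,y)\in Z$ with $t,s\le\bar t$. Let the minimum $m<\delta$ be attained at $(t_1,x_1)$, $(s_1,y_1)$. Up to time $\bar t$ the two sets have positive distance, so $r=|x_1-y_1|>0$ for large $K$. By \eqref{sep}, $t_1,s_1>0$. By the first paragraph,
\begin{equation}\label{shift}
u(t,x)\le v(s,y)\qquad\text{if }t,s\le\bar t\text{ and }|x-y|+K|t-s|<m .
\end{equation}
Fix $p_0<p_1<p_2<p_3<p$, then $\alpha>0$ with $p_1(1+2K\alpha)<p_2$, and let $\eps>0$ be small.

For $t\in[t_1-\alpha\eps,t_1]$ the set $W_t$ avoids $B_{r-K\alpha\eps}(y_1)$. On this interval let $\rho$ increase linearly from $r-(1+K\alpha)\eps$ to $r$. Its speed does not depend on $\eps$. By \eqref{radial}, $w=p_3E_\gamma(|x-y_1|-\rho(t))$ is an upper $p$-barrier on $\Q=[t_1-\alpha\eps,t_1]\times\overline B_{r+\eps}(y_1)$ for some $\gamma<0$ independent of $\eps$. On $W\cap\partial_P\Q$ we have $w\ge p_3E_\gamma(\eps)>p_2\eps$, whereas $w(t_1,x_1)=0$. Hence there is $(t_2,x_2)\in\Q$ with $u(t_2,x_2)>p_2\eps$.

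By \eqref{shift}, $v>p_2\eps$ on $[s_1-\alpha\eps,s_1]\times\overline B_{r'}(x_2)$, where $r'=r-2K\alpha\eps$. On this time interval let $\rho$ increase linearly from $r'$ to $r+\eps$. For some $\gamma>0$ independent of $\eps$, the function $p_1E_\gamma(\rho(s)-|y-x_2|)$ is a lower $p_0$-barrier on the annulus $r'<|y-x_2|<2r$. On the inner sphere it is at most $p_1E_\gamma((1+2K\alpha)\eps)<p_2\eps$, and on the rest of the parabolic boundary it is negative. Therefore $v(s_1,\cdot)>0$ on $\overline B_{r+\eps}(x_2)$. This ball contains $y_1$, a contradiction.
\end{proof}

\begin{lemma}\label{lemlip}
Let $p_*>0$ and $a<a'$. Suppose that for every $p\in(0,p_*)$ there is $W$ such that $(u,W)$ is a $p$-subsolution for $g+a$, and that $v$ is a $p_*$-supersolution for $g+a'$. Then, with $C_0=2\max(\operatorname{Lip}g,p_*)$,
\[
u(t,y)\le v(t,x)+C_0|x-y|\qquad\text{for all }t,x,y .
\]
\end{lemma}

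\begin{proof}
Take $r\in(1,2)$ and $p\in(p_*/r,p_*)$. Then $(ru,W)$ is an $rp$-subsolution. Put
\[
\tilde u(t,x)=\sup_{y\in W_t}\big(ru(t,y)-C_0|x-y|\big),\qquad\widetilde W=\{\tilde u\ge0\}.
\]
The function $\tilde u$ is upper semicontinuous, and $\tilde u_+$ is subcaloric as a supremum of subcaloric functions. We show that $(\tilde u_+,\widetilde W)$ is an $rp$-subsolution. Let $w$ be an upper $rp$-barrier with $\tilde u<w$ on $\widetilde W\cap\partial_P\Q$, and suppose that $(t,x)\in\widetilde W\cap\Q$ is an earliest point with $\tilde u\ge w$. Then $\tilde u_+\le w_+$ before time $t$, and by subcaloricity also near $x$ at time $t$. The strict inequality for $w$ excludes $w(t,x)>0$, so $w(t,x)\le0=\tilde u(t,x)$. If the supremum were attained at $y\ne x$, then $\tilde u$ would grow with slope $C_0>rp$ from $x$ towards $y$, which $w_+$ does not. Hence $(t,x)\in W$, contradicting the subsolution property of $(ru,W)$.

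Finally $\tilde u(0,\cdot)\le r(g+a)$, and $r(g+a)<g+a'$ on $\{g+a\ge0\}$ for $r$ close to $1$. Proposition \ref{propcomp} gives $\tilde u_+\le v$.
\end{proof}

\subsection{Identification of the limit}

Define the deterministic relaxed limits
\begin{align*}
\uo(t,x)&=\inf\{m:\ u^N\le m\text{ w.h.p.\ on some fixed neighbourhood of }(t,x)\},\\
\uu(t,x)&=\sup\{m:\ u^N\ge m\text{ w.h.p.\ on some fixed neighbourhood of }(t,x)\},
\end{align*}
with neighbourhoods taken in $[0,\infty)\times\R^d$. They are upper and lower semicontinuous, respectively. By Lemma \ref{lemheat}(i),
\begin{equation}\label{apriori}
0\le\uu\le\uo\le e^{t\Delta}g_+ .
\end{equation}
For $0<p<p_*$, call a point \emph{dry} if it has a neighbourhood such that, in the corresponding microscopic region, w.h.p.\ $\phi^N<\kappa R$ and all points of $\tau_N\N_0\times\Z^d$ are marked. Let $W^p$ be the set of points that are not dry. It is closed, and $\uo=0$ outside $W^p$.

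\begin{proposition}\label{proplimit}
For $0<p<p_*$, the pair $(\uo,W^p)$ is a $p$-subsolution for $g$. For every value of $\beta$, the function $\uu$ is a $p_*$-supersolution for $g$.
\end{proposition}

\begin{proof}
Let $w$ be an upper $p$-barrier with $\uo<w$ on $W^p\cap\partial_P\Q$. By compactness, the same is true of $w-\delta$ for small $\delta$, on a slightly longer cylinder. We apply Lemma \ref{lembarrier} to $w-\delta$ with $n=N$, $\ell=R$, $\tau=\tau_N$ and the marking of Proposition \ref{propmark}. A time shift by at most $\tau_N/N^2$ makes the initial time a multiple of $\tau_N$. Near every point of $\partial_P\Q$ the hypotheses of the lemma hold w.h.p. At a dry point this is the definition, and at any other point it follows from $0\le\uo<w-\delta$. By compactness they hold w.h.p.\ on all of $\mathcal P$. Hence, inside the cylinder, $\uo\le(w-\delta)_+$ and all points with $w<\delta$ are dry. Thus $\uo<w$ on $W^p\cap\Q$.

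A lower $p_*$-barrier $w$ is a lower $p$-barrier for some $p>p_*$. If $w<\uu$ on $\partial_P\Q$, we argue in the same way with $w+\delta$. Marks are required only near points of $\partial_P\Q$ where $w+\delta\ge0$. There $\uu>0$, so the marks are present w.h.p.\ by Lemma \ref{lemgood}. We obtain $\uu\ge w+\delta$ on $\Q$.

If the cylinder starts at time $0$, the hypothesis on its bottom concerns only $\phi_0^N$. By Condition \ref{cond} and Lemma \ref{lemgood}, it is then enough to assume on the bottom that $g<w$ on $\{g\ge0\}$, respectively that $w<g_+$. The barriers in (S1) and (S2) now give $W^p_0\subset\{g\ge0\}$ and $\uu(0,\cdot)\ge g_+$. Finally, $\uo(0,\cdot)\le g_+$ by \eqref{apriori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\uo_a,\uu_a,W^p_a$ belong to the initial values $N(g(\cdot/N)+a)_+$. By Proposition \ref{proplimit} and Lemma \ref{lemlip},
\begin{equation}\label{order}
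\uo_a(t,y)\le\uu_{a'}(t,x)+C_0|x-y|\qquad\text{for }a<a' .
\end{equation}
Hence the monotone limits
\[
u^+=\lim_{a\downarrow0}\uo_a=\lim_{a\downarrow0}\uu_a,\qquad u^-=\lim_{a\uparrow0}\uo_a=\lim_{a\uparrow0}\uu_a
\]
exist, equal $g_+$ at time $0$ and are $C_0$-Lipschitz in space. They are also continuous in time. Indeed, \eqref{order} and subcaloricity give $\uo_a(t+s,x)\le\uu_{a'}(t,x)+C\sqrt s$. Conversely, \eqref{order} and the barrier in (S2), with $A=C_0^2/\sqrt s$ and $m=\uo_a(t,x)-\sqrt s$, give $\uu_{a'}(t+s,x)\ge\uo_a(t,x)-C\sqrt s$. The barrier is admissible whenever this bound is not trivial. By Dini's theorem for semicontinuous functions, the four limits are locally uniform.

Since small constants may be added to barriers, $u^\pm$ are $p_*$-supersolutions. Take $a_j\to0$ from the relevant side and $p_j\uparrow p_*$, and let $W$ be the set of limit points of the sets $W^{p_j}_{a_j}$. Then $u^\pm$ vanishes outside $W$, and $W_0\subset\{g\ge0\}$ by (S1). Let $w$ be an upper $p_*$-barrier with $u^\pm<w$ on $W\cap\partial_P\Q$. For small $\delta$ and large $j$, the function $w-\delta$ is an upper $p_j$-barrier on a slightly longer cylinder, and it exceeds $\uo_{a_j}$ on the part of the parabolic boundary lying in $W_{a_j}^{p_j}$. Letting $j\to\infty$ gives $u^\pm<w$ on $W\cap\Q$. So $u^\pm$ are solutions with datum $g$.

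By Lemma \ref{lemlip}, every solution $u$ with datum $g$ satisfies $\uo_{-a}\le u\le\uu_a$ for $a>0$, hence $u^-\le u\le u^+$. For the same reason $u^-\le\uu\le\uo\le u^+$ for all initial values allowed by Condition \ref{cond}. The assertion follows by covering $\mathcal K$ with finitely many neighbourhoods.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{apriori} we have to show that $\uu\ge e^{t\Delta}g_+$, and we may assume $g_+\not\equiv0$. By Proposition \ref{proplimit}, $\uu$ is a $0$-supersolution. Suppose that $\uu>0$ on some set $[t_0,t_1]\times\overline B_r(z)$. Use the lower barrier $p_1E_\gamma(\rho(t)-|x-z|)$ on an annulus with inner radius $r$, where $\rho$ grows from $r$ at an arbitrary speed, $\gamma$ is large and then $p_1$ is small. It shows that $\uu>0$ on $(t_0,t_1]\times\R^d$.

By (S2) this applies with $t_0=0$ and some $t_1>0$. Let $t^*$ be the supremum of the times up to which $\uu$ is positive everywhere. On $(0,t^*)\times\R^d$ the function $\uu$ is supercaloric, so $\uu\ge e^{t\Delta}g_+$ there. If $t^*$ were finite, (S2) would provide a set as above with $t_0<t^*<t_1$. Hence $t^*=\infty$.
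\end{proof}

\section{Application to particular initial profiles}\label{secappl}

It remains to prove Theorem \ref{thm2}. Uniqueness results of the types (ii) and (iii) are known for other notions of solution, see \cite{LVW01,Pe02,Ki03}, and the scaling argument below is the usual one.

\subsection{Generic and star-shaped drops}

Let $u_a^\pm$ be the extremal solutions with datum $g+a$. By Lemma \ref{lemlip}, $u_a^+\le u_{a'}^-$ for $a<a'$. At a fixed point the open intervals $(u_a^-,u_a^+)$ are thus disjoint, and only countably many of them are nonempty. Taking all rational points and using continuity proves (i).

For $r>1$, the function $u_r(t,x)=r\,u^-(t/r^2,x/r)$ is a $p_*$-supersolution. Under the assumption of (ii), $u_r(0,\cdot)>(1+\delta)g$ on the compact set $\{g\ge0\}$ for some $\delta>0$. Proposition \ref{propcomp}, applied to $(1+\delta)u^+$, gives $u^+\le u_r$. Letting $r\downarrow1$ proves (ii). For concave $g$ we have $r\,g(x/r)\ge g(x)+(r-1)g(0)$.

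\subsection{Smooth solutions}

Let $U$ be as in (iii). Choose a smooth function $\chi:\R\to[\frac12,2]$ with $\chi'(0)=-M$, and put
\[
w^\pm=U\pm a\,\chi(U),\qquad a=\delta e^{Kt}.
\]
We work on a ball that contains, up to time $t_1$, the set $\{U\ge0\}$ and the set $W$ belonging to $u^+$. Let $\delta$ be small. Since $\nabla U\ne0$ on $\{U=0\}$, we have $\big||\nabla U|-p_*\big|\le Ca$ on $\{w^\pm=0\}$ and $|(\partial_t-\Delta)U|\le Ca$ on $\{w^\pm\ge0\}$, where $C$ does not depend on $M$ and $K$. Moreover,
\begin{align*}
|\nabla w^\pm|&=(1\pm a\chi'(U))\,|\nabla U|,\\
(\partial_t-\Delta)w^\pm&=(1\pm a\chi'(U))(\partial_t-\Delta)U\pm a\big(K\chi(U)-\chi''(U)|\nabla U|^2\big).
\end{align*}
Choose $M$ large, then $K$ large, then $\delta$ small. Then $w^+$ is an upper and $w^-$ a lower $p_*$-barrier, and the required strict inequalities hold on the parabolic boundary. Hence $w^-\le u^-\le u^+\le(w^+)_+$. Letting $\delta\to0$ proves (iii) and completes the proof of Theorem \ref{thm2}. \qed

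\begin{thebibliography}{LVW01}

\bibitem[BS91]{BS91} G.~Barles and P.~E.~Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. \emph{Asymptotic Anal.} 4 (1991), 271--283.

\bibitem[BCF15]{BCF15} E.~Bolthausen, T.~Chiyonobu and T.~Funaki. Scaling limits for weakly pinned Gaussian random fields under the presence of two possible candidates. \emph{J. Math. Soc. Japan} 67 (2015); arXiv:1406.7766.

\bibitem[BDZ00]{BDZ00} E.~Bolthausen, J.-D.~Deuschel and O.~Zeitouni. Absence of a wetting transition for a pinned harmonic crystal in dimensions three and larger. \emph{J. Math. Phys.} 41 (2000), 1211--1223.

\bibitem[CV95]{CV95} L.~A.~Caffarelli and J.~L.~V\'azquez. A free-boundary problem for the heat equation arising in flame propagation. \emph{Trans. Amer. Math. Soc.} 347 (1995), 411--441.

\bibitem[CV00]{CV00} P.~Caputo and Y.~Velenik. A note on wetting transition for gradient fields. \emph{Stochastic Process. Appl.} 87 (2000), 107--113.

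\bibitem[De99]{De99} T.~Delmotte. Parabolic Harnack inequality and estimates of Markov chains on graphs. \emph{Rev. Mat. Iberoamericana} 15 (1999), 181--232.

\bibitem[DEO19]{DEO19} J.-D.~Deuschel, H.~Elad Altman and T.~Orenshtein. On the gradient dynamics associated with wetting models. arXiv:1908.08850.

\bibitem[DGZ05]{DGZ05} J.-D.~Deuschel, G.~Giacomin and L.~Zambotti. Scaling limits of equilibrium wetting models in $(1+1)$-dimension. \emph{Probab. Theory Related Fields} 132 (2005), 471--500.

\bibitem[EP14]{EP14} H.-J.~Engelbert and G.~Peskir. Stochastic differential equations for sticky Brownian motion. \emph{Stochastics} 86 (2014), 993--1021.

\bibitem[FGV16]{FGV16} T.~Fattler, M.~Grothaus and R.~Vo{\ss}hall. Construction and analysis of a sticky reflected distorted Brownian motion. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016), 735--762.

\bibitem[Fu03]{Fu03} T.~Funaki. Hydrodynamic limit for $\nabla\phi$ interface model on a wall. \emph{Probab. Theory Related Fields} 126 (2003), 155--183.

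\bibitem[Fu05]{Fu05} T.~Funaki. Stochastic interface models. In \emph{Lectures on Probability Theory and Statistics}, Lecture Notes in Math.\ 1869, Springer, 2005.

\bibitem[FSa04]{FSa04} T.~Funaki and H.~Sakagawa. Large deviations for $\nabla\varphi$ interface model and derivation of free boundary problems. \emph{Adv. Stud. Pure Math.} 39 (2004), 173--211.

\bibitem[FSp97]{FSp97} T.~Funaki and H.~Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.} 185 (1997), 1--36.

\bibitem[GV14]{GV14} M.~Grothaus and R.~Vo{\ss}hall. Strong Feller property of sticky reflected distorted Brownian motion. arXiv:1410.6040.

\bibitem[GPV88]{GPV88} M.~Z.~Guo, G.~C.~Papanicolaou and S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118 (1988), 31--59.

\bibitem[Ki03]{Ki03} I.~C.~Kim. A free boundary problem arising in flame propagation. \emph{J. Differential Equations} 191 (2003), 470--489.

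\bibitem[KP11]{KP11} I.~C.~Kim and N.~Po\v{z}\'ar. Viscosity solutions for the two-phase Stefan problem. \emph{Comm. Partial Differential Equations} 36 (2011); arXiv:1010.4285.

\bibitem[La14]{La14} H.~Lacoin. The scaling limit of polymer pinning dynamics and a one dimensional Stefan freezing problem. \emph{Comm. Math. Phys.} 331 (2014), 21--66.

\bibitem[Law91]{Law91} G.~F.~Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.

\bibitem[LVW01]{LVW01} C.~Lederman, J.~L.~V\'azquez and N.~Wolanski. Uniqueness of solution to a free boundary problem from combustion. \emph{Trans. Amer. Math. Soc.} 353 (2001), 655--692.

\bibitem[Pe02]{Pe02} A.~Petrosyan. On existence and uniqueness in a free boundary problem from combustion. \emph{Comm. Partial Differential Equations} 27 (2002), 763--789.

\bibitem[PY08]{PY08} A.~Petrosyan and N.~K.~Yip. Nonuniqueness in a free boundary problem from combustion. \emph{J. Geom. Anal.} 18 (2008), 1098--1126.

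\bibitem[Pr74]{Pr74} C.~J.~Preston. A generalization of the FKG inequalities. \emph{Comm. Math. Phys.} 36 (1974), 233--241.

\end{thebibliography}

\end{document}
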